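\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Galois parameters of automorphic supersingular representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fY}{{\mathfrak Y}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\rb}{\overline{\rho}}

\begin{document}
\maketitle

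\begin{abstract}
Let $F$ be a finite extension of $\Q_p$, let $n\ge2$, and let $\pi$ be an irreducible mod $p$ representation of $\GL_n(F)$ with a generic Serre weight. Suppose that $\pi$ is contained in a Hecke eigenspace of mod $p$ automorphic forms whose local Galois representation $\rb$ is irreducible. We prove that $\pi$ alone determines $\rb$. More generally, the local Galois representations of any two eigenspaces containing $\pi$ have a common constituent. The constituent is computed by a left exact functor, defined through the Breuil--Kisin cohomology of the first Drinfeld covering. The main step is to find each generic weight in the socle of the mod $p$ de Rham cohomology of a Deligne--Lusztig variety.
\end{abstract}

\tableofcontents

\vspace{0.6cm}

\begin{center}{\Large{\bf Introduction}}\end{center}

Let $F$ be a finite extension of $\Q_p$ with residue field $\F_q$, let $k$ be a finite extension of $\F_q$, and put $G=\GL_n(F)$ with $n\ge2$. One expects the irreducible $n$-dimensional representations of $\Gal(\overline F/F)$ over $k$ to be parameters of supersingular representations of $G$. For $\GL_2(\Q_p)$ this expectation is realized by Colmez's functor \cite{col}. For all $n$ and $F$, Grosse-Kl\"onne \cite{gk} realized it with supersingular modules over the pro-$p$-Iwahori Hecke algebra in place of representations of $G$. His paper closes with proposals for attaching Galois representations to the supersingular $G$-representations themselves.

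Any such assignment has to pass a global test. Let $S$ be a space of $k$-valued automorphic forms on a definite unitary similitude group which has $G$ as a factor at $p$, with infinite level at this factor (see subsection \ref{global} for the precise setting). A Hecke eigenspace $S[\fm]$ is an admissible representation of $G$, and it comes with an $n$-dimensional representation $\rb_{\fm}$ of $\Gal(\overline F/F)$. If $\rb_\fm$ is irreducible, then the irreducible subrepresentations $\pi$ of $S[\fm]$ are supersingular (see \cite{egh}), and their parameter ought to be $\rb_\fm$. But one and the same $\pi$ may occur in many eigenspaces, on many unitary groups. So the first question is whether $\rb_\fm$ depends only on $\pi$.

We answer this question when $\pi$ has a generic Serre weight. Genericity is an explicit congruence condition on the highest weight, stated below. For fixed $n$ and $[F:\Q_p]$, the proportion of weights which satisfy it tends to $1$ as $p$ grows.\\

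{\bf Theorem A:} {\it Let $\pi$ be an admissible representation of $G$ over $k$ with a generic weight. Suppose that $\pi$ embeds into two Hecke eigenspaces $S[\fm]$ and $S'[\fm']$, possibly belonging to different number fields, groups and levels. Then $\rb_\fm$ and $\rb_{\fm'}$ have a common irreducible constituent. In particular, if $\rb_\fm$ is irreducible then $\rb_\fm\cong\rb_{\fm'}$.}\\

Thus $\pi\mapsto\rb_\fm$ is a well defined map on the supersingular representations with a generic weight which occur in eigenspaces with $\rb_\fm$ irreducible. It is given by a local construction.\\

{\bf Theorem B:} {\it To each admissible representation $\pi$ of $G$ over $k$ one can attach, by purely local means, a finite dimensional semisimple representation $\rho(\pi)$ of $\Gal(\overline F/F)$ over $k$ with the following property. If $\pi$ has a generic weight and embeds into $S[\fm]$, then $\rho(\pi)$ is non-zero and each of its irreducible constituents is a constituent of $\rb_\fm$. If moreover $\rb_\fm$ is irreducible, then $\rho(\pi)\cong\rb_\fm^{\,\oplus a}$ for some $a\ge1$.}\\

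No hypothesis on the global Galois representation is made, and $F$ may be ramified. By weight elimination (\cite{enns}, \cite{llhl}, and \cite{llhlm} for ramified $F$), all weights of $S[\fm]$ are generic once $\rb_\fm$ is sufficiently generic. The theorems then apply to every non-zero subrepresentation of $S[\fm]$.

Earlier results recover $\rb_\fm$ from the {\it whole} eigenspace. Scholze \cite{sch} did this for $n=2$ and irreducible $\rb_\fm$, by means of his functor. Liu \cite{liu} and Liu and Qian \cite{lq} extended it to larger $n$, assuming that completed homology is flat over the Hecke algebra. Le, Le Hung, Morra, Park and Qian \cite{llhmpq} treated generic Fontaine--Laffaille representations. These arguments use vectors of $S[\fm]$ which need not lie in a given subrepresentation. For $n=2$ and $F$ unramified, the work of Breuil and Pa\v sk\=unas \cite{bp} gives control over subrepresentations. For general $n$ we know of no substitute for it; in particular, $S[\fm]$ is not known to have an isotypic socle.

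Here is an outline of the construction. The first covering of Drinfeld's symmetric space has a log smooth model over a tame extension of the base. We cut out a direct summand $\fM$ of the mod $p$ Breuil--Kisin cohomology of this model. It is a module over $\overline\F_p[[u]]$ with a Frobenius $\varphi$ and an action of $G$. The $\varphi$-module $\Hom_G(\pi^\vee,\fM)$ has finite rank, and it gives rise to a Galois representation $V(\pi)$ with semisimplification $\rho(\pi)$. The functor $V$ is modelled on the tame part of Scholze's functor, and on the study of the Drinfeld tower of $\GL_2(\Q_p)$ in \cite{cdn}. It is left exact, so by $p$-adic uniformization $V(\pi)$ lies in the cohomology of a Shimura variety if $\pi\subset S$.

What has to be shown is that this particular subspace of the cohomology is not zero. Modulo $u$, the module $\fM$ is coinduced from de Rham cohomology groups $H_\theta$ of the Coxeter Deligne--Lusztig variety of $\GL_n(\F_q)$, where $\theta$ runs over the generic characters of $\F_{q^n}^\times$. Since $V$ is only left exact, knowing the composition factors of the $H_\theta$ is of no help. We need their socles.\\

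{\bf Theorem C:} {\it For each generic weight $\sigma$ there is a generic $\theta$ such that the dual of $\sigma$ is a subrepresentation of $H_\theta$.}\\

If $\sigma$ has highest weight $\lambda$, then $\theta=n+\sum_a(\lambda_a-1)q^{a-1}$ works. As in \cite{gk}, a character of the split torus is thus turned into a character of $\F_{q^n}^\times$ by reading its components as $q$-adic digits. For $n=2$ the groups $H_\theta$ were analysed by Haastert and Jantzen \cite{hj}; for their crystalline lifts in general see \cite{gkdl}. We write down an explicit top degree form and prove that it is not exact. This is done without any degeneration of the Hodge spectral sequence. We push the question down to the affine space of Dickson invariants, where it becomes a differential equation with constant coefficients.

Theorem C produces a non-zero map $\pi^\vee\to\fM/u\fM$. The action of tame inertia extends it to $\fM/u^r\fM$ for a fairly large $r$, and iteration of $\varphi$ then gives a non-zero map to $\fM$. This last step is the familiar argument which bounds $u$-torsion in Breuil--Kisin cohomology, see e.g.\ \cite{ll}.

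Let us say what we do not prove. We treat neither non-generic weights nor subquotients of $S[\fm]$ which are not subrepresentations. For reducible $\rb_\fm$ we recover some constituents, but not necessarily all. The converse question, whether $\rb_\fm$ determines $S[\fm]$, is not addressed; see \cite{local} for a discussion in the case $n=2$.\\

{\bf Notations:} Let $\cO$ be the ring of integers of $F$, let $\varpi$ be a uniformizer, let $e$ be the ramification index of $F/\Q_p$, and write $q=p^f$ and $N=q^n-1$. Let $C$ be the completion of $\overline F$, let $\breve F\subset C$ be the completion of the maximal unramified extension, and let $\F$ be its residue field. Put $K=\GL_n(\cO)$, $G_0=\GL_n(\F_q)$ and $K_1=\ker(K\to G_0)$. Admissible representations are smooth. We write $\Vert\alpha\Vert$ for the distance of a real number $\alpha$ from $\Z$, and $\varepsilon_1,\ldots,\varepsilon_n$ for the standard basis of $\Z^n$.

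A {\it weight} is an irreducible representation of $G_0$ over $\F$. It is the restriction of a simple $\GL_n$-module $L(\lambda)$ whose highest weight has the form
$$\lambda=\sum_{j=0}^{f-1}p^j\lambda^{(j)},\qquad 0\le\lambda^{(j)}_a-\lambda^{(j)}_{a+1}\le p-1\quad\mbox{ for }1\le a\le n,$$
where $\lambda^{(j)}_{n+1}=0$. The weights of a smooth representation $\pi$ of $G$ over $k$ are those which embed $K$-equivariantly into $\pi\otimes_{\F_p}\F$. For the representation theory of $\GL_n$ we refer to \cite{jan}.\\

{\bf Definition:} The weight $L(\lambda)$ is {\it generic} if, for all $j$ and all $1\le a<b\le n$, the distance of $\lambda^{(j)}_a-\lambda^{(j)}_b$ from $p\Z$ is larger than $4en^3$.\\

Generic weights exist only if $p>8en^3$, and we assume this throughout.

\section{De Rham cohomology of the Deligne--Lusztig variety}

All varieties in this section are over $\F$.

\subsection{The variety and its compactification}

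For a matrix or a column vector $y$, let $y^{[i]}$ be obtained by raising all entries to the power $q^i$. For $x\in{\mathbb A}^n$ consider the square matrix
$$g(x)=(x,x^{[1]},\ldots,x^{[n-1]}).$$
The Dickson invariants $c_0,\ldots,c_{n-1}$ are defined by $x^{[n]}=\sum_ic_i(x)x^{[i]}$. They generate the ring of $G_0$-invariant polynomials, and $c_i$ is homogeneous of degree $q^n-q^i$. The invariant $c_0=(-1)^{n-1}\det g(x)^{q-1}$ is, up to sign, the product of all non-zero $\F_q$-rational linear forms. The Deligne--Lusztig variety (\cite{dl} 2.2) is
$$X=\{x\in{\mathbb A}^n\,;\,c_0(x)=1\}.$$
The group $T=\F_{q^n}^\times$ acts on it by scalars, and $X/T$ is the complement of the rational hyperplanes in ${\mathbb P}^{n-1}$. On the other hand, $(c_1,\ldots,c_{n-1}):X\to{\mathbb A}^{n-1}$ is a $G_0$-torsor, being the restriction of the Lang map to companion matrices.

Let $\partial_1,\ldots,\partial_{n-1}$ be the vector fields on $X$ dual to $dc_1,\ldots,dc_{n-1}$. Let $J_i$ be the elementary matrix with entry $1$ at $(i+1,1)$. The $J_i$ commute with each other. Differentiating the equation which defines the $c_i$ gives
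\begin{equation}\label{ode}\partial_ix=-x^{[i]},\qquad\qquad\partial_i\,g(x)=-g(x)J_i.\end{equation}

Let $B\subset\GL_n$ be the upper triangular Borel subgroup. For $\mu\in\Z^n$ let $\cO(\mu)$ be the line bundle on $\GL_n/B$ whose sections are the functions with $s(gb)=\mu(b)s(g)$. By Kempf's theorem it has no higher cohomology if $\mu_1\ge\ldots\ge\mu_n$. Let ${\mathfrak h}$ be the space of matrices $y$ with $y_{ji}=0$ for $j\ge i+2$, and put
$$\widetilde Y=\{g\in\GL_n\,;\,g^{-1}g^{[1]}\in{\mathfrak h}\},\qquad\qquad Y=\widetilde Y/B.$$
So $Y$ is the variety of flags $\cV_\bullet$ with $\cV_i^{[1]}\subset\cV_{i+1}$ for all $i$. The Lang map $\widetilde Y\to{\mathfrak h}$ is \'etale, and it is $B$-equivariant for the action $y\mapsto b^{-1}yb^{[1]}$. Hence $Y$ is smooth and projective of dimension $n-1$, and the equations $y_{i+1,i}=0$ define smooth divisors $D_1,\ldots,D_{n-1}$ whose sum $D$ has normal crossings. We have $\cO(D_i)\cong\cO(q\varepsilon_i-\varepsilon_{i+1})$. The divisor $D_i$ is the locus where $\cV_i$ is rational, and $G_0$ permutes its components transitively.

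The map $\cV_\bullet\mapsto\cV_1$ identifies $Y$ with the successive blowing up of ${\mathbb P}^{n-1}$ in all rational linear subspaces, see \cite{wang}. Indeed, adjoining $\cV_{i+1}$ to $(\cV_1,\ldots,\cV_i)$ blows up the locus where $\cV_i$ is rational. The map $x\mapsto g(x)B$ identifies $X/T$ with $Y-D$.

Fix a rational flag and let its $j$-th member vary. This gives a projective line in $Y$, and we write $\deg_j$ for the degree on it. Then $\deg_j\cO(\mu)=\mu_j-\mu_{j+1}$, hence
\begin{equation}\label{deg}\deg_j\Big(\sum_i\beta_iD_i\Big)=(q+1)\beta_j-q\beta_{j+1}-\beta_{j-1}\qquad\mbox{ with }\beta_0=\beta_n=0.\end{equation}
We write $\Omega^b=\Omega^b_Y(\log D)$, and $\cT$ for the dual of $\Omega^1$.

\begin{lem}\label{kempf} (a) $\Omega^{n-1}$ is of the form $\cO(\mu)$, and $\deg_j\Omega^{n-1}=q-1$ for all $j$.

(b) If $\deg_j\cO(\mu)\ge(2n-3)(q+1)$ for all $j$, then $H^a(Y,\bigwedge^c\cT\otimes\cO(\mu))=0$ for all $a>0$ and all $c$.
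\end{lem}

{\sc Proof:} The logarithmic tangent bundle of $\widetilde Y$ is pulled back from ${\mathfrak h}$. Descending it to $Y$ we get an exact sequence
$$0\longrightarrow{\mathcal A}\longrightarrow{\mathcal B}\longrightarrow\cT\longrightarrow0.$$
Here ${\mathcal A}$ comes from the Lie algebra of $B$ and is an iterated extension of the $\cO(\varepsilon_i-\varepsilon_j)$ with $j\le i$. The bundle ${\mathcal B}$ is an iterated extension of the $\cO(q\varepsilon_i-\varepsilon_j)$ with $j\le i$ and of $n-1$ trivial bundles, which come from the vector fields $y_{i+1,i}\,\partial/\partial y_{i+1,i}$. So $\det\cT\cong\cO((q-1)\sum_ii\varepsilon_i)$, which is (a).

The variety $Y$ is the zero scheme of a regular section of a bundle on $\GL_n/B$ which is an iterated extension of the $\cO(q\varepsilon_i-\varepsilon_j)$ with $j\ge i+2$. The terms of the Koszul resolution of $\cO_Y$ are therefore built from line bundles all of whose degrees are $\ge-(n-2)(q+1)$. By Kempf's theorem, $\cO(\mu)$ has no higher cohomology on $Y$ if all its degrees are $\ge(n-2)(q+1)$. Next, for $c\le n-1$ the bundle $\bigwedge^c\cT$ has a left resolution by the $\Gamma^i{\mathcal A}\otimes\bigwedge^{c-i}{\mathcal B}$, where $\Gamma^i$ denotes divided powers. These are built from line bundles with degrees $\ge-(n-1)(q+1)$. This proves (b).\hfill$\Box$

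\subsection{Vanishing outside the middle degree}

We identify $\Z/N$ with the character group of $T$. A $\theta$-eigenfunction on $X$ is a function with $s(tx)=t^\theta s(x)$ for $t\in T$. Then $s^N$ is a rational function on $Y$, and we define the order of $s$ along a component of $D$ to be that of $s^N$, divided by $N$. Now $s$ is the restriction of a homogeneous rational function $P$ of any prescribed degree $d\equiv\theta$ modulo $N$, and $s^N=P^N/c_0^d$. Along a rational subspace of dimension $i$, the polynomial $c_0$ vanishes to order $q^{n-i}-1$. So the order of $s$ along a component of $D_i$ lies in $\alpha_i(\theta)+\Z$, where
$$\alpha_i(\theta)\in[0,1),\qquad\qquad\alpha_i(\theta)\equiv-\frac{(q^{n-i}-1)\theta}{N}\mbox{ modulo }\Z.$$

Let $\cL_\theta$ be the sheaf on $Y$ of $\theta$-eigenfunctions of non-negative order along $D$. It is a line bundle of the form $\cO(\mu)$, and $\cL_\theta^N\cong\cO(-\sum_iN\alpha_i(\theta)D_i)$. Formula (\ref{deg}) shows $\deg_j\cL_\theta>-(q+1)$. The differential of $X$ induces a logarithmic connection on $\cL_\theta$. Its residue along $D_i$ is the image in $\F_p$ of $\alpha_i(\theta)\in\Z_{(p)}$. Put
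$$H_\theta={\mathbb H}^{n-1}(Y,\Omega^\bullet\otimes\cL_\theta).$$

{\bf Definition:} The character $\theta$ is {\it generic} if $\Vert p^s(q^i-1)\theta/N\Vert>2en^2/p$ for all $s\ge0$ and all $1\le i\le n-1$. Let $\Theta\subset\Z/N$ be the set of generic characters. It is stable under multiplication by $p$ and by $-1$.\\

Put $R=(2n-2)\sum_i(n-i)D_i$ and $\cK_\theta^b=H^0(Y,\Omega^b\otimes\cL_\theta(R))$. Then $\cK^\bullet_\theta$ is a $G_0$-stable subcomplex of the complex of global differential forms on $X$.

\begin{pro}\label{vanish} For $\theta\in\Theta$, the hypercohomology of $\Omega^\bullet\otimes\cL_\theta$ is computed by $\cK_\theta^\bullet$, and it vanishes in all degrees different from $n-1$.
\end{pro}

{\sc Proof:} The number $m=p\alpha_i(p^{-1}\theta)-\alpha_i(\theta)$ is an integer, and $2n^2\le m<p-2n^2$ by genericity. As $\alpha_i(\theta)\equiv-m$ modulo $p$, we see that $\alpha_i(\theta)+l$ is a $p$-adic unit for all integers $l$ with $|l|<2n^2$. The coefficients of $R$ are smaller than $2n^2$. If the residue of a logarithmic connection ${\mathcal E}$ along $D_i$ is invertible, then ${\mathcal E}(-D_i)\subset{\mathcal E}$ induces a quasi-isomorphism of logarithmic de Rham complexes (\cite{ev} section 2). Applying this repeatedly, we find that
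$$\Omega^\bullet\otimes\cL_\theta(-R)\ \subset\ \Omega^\bullet\otimes\cL_\theta\ \subset\ \Omega^\bullet\otimes\cL_\theta(R)$$
are quasi-isomorphisms.

By formula (\ref{deg}) we have $\deg_jR\ge(2n-2)(q-1)$. As $q\ge4n-3$, all degrees of $\Omega^{n-1}\otimes\cL_\theta(R)$ are at least $(2n-2)(q-1)-2\ge(2n-3)(q+1)$. Since $\Omega^b=\bigwedge^{n-1-b}\cT\otimes\Omega^{n-1}$, Lemma \ref{kempf} shows that $\Omega^b\otimes\cL_\theta(R)$ has no higher cohomology. So $\cK^\bullet_\theta$ computes the hypercohomology, which therefore vanishes in degrees $>n-1$.

No $\alpha_i(\theta)$ is zero, so $\cL_\theta^{-1}(-D)=\cL_{-\theta}$. Hence $\Omega^b\otimes\cL_\theta(-R)$ is Serre dual to $\Omega^{n-1-b}\otimes\cL_{-\theta}(R)$ and has cohomology only in degree $n-1$. This gives the vanishing in degrees $<n-1$.\hfill$\Box$

\subsection{Weights in the socle}

Fix a generic weight $\sigma=L(\lambda)$ and a highest weight vector $v_\lambda$. Consider the $\sigma$-valued form
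$$\omega=g(x)v_\lambda\cdot dc_1\wedge\ldots\wedge dc_{n-1}$$
on $X$. It is $G_0$-invariant, because $g(\gamma x)=\gamma g(x)$ for $\gamma\in G_0$. Since $g(tx)=g(x)\,{\rm diag}(t,t^q,\ldots,t^{q^{n-1}})$, it is an eigenform under $T$ with character
$$\theta=\sum_{a=1}^n\lambda_aq^{a-1}+\sum_{i=1}^{n-1}(1-q^i)=n+\sum_{a=1}^n(\lambda_a-1)q^{a-1}.$$

\begin{lem}\label{holo} We have $\theta\in\Theta$ and $\omega\in\sigma\otimes H^0(Y,\Omega^{n-1}\otimes\cL_\theta)$.
\end{lem}

{\sc Proof:} Modulo $N$, multiplication by $p$ permutes the powers $p^0,\ldots,p^{nf-1}$ cyclically, and $q^i-1$ kills $\sum_aq^{a-1}$. Therefore $p^s(q^i-1)\theta\equiv\sum_{m=0}^{nf-1}d_mp^m$, where each $d_m$ differs by at most $n$ from some $\lambda^{(j)}_a-\lambda^{(j)}_b$ with $a\ne b$. From $|d_m|\le n(p-1)$ we get
$$\Big|\frac1N\sum_md_mp^m-\frac{d_{nf-1}}p\Big|\le\frac np.$$
Hence $\Vert p^s(q^i-1)\theta/N\Vert>(4en^3-2n)/p>2en^2/p$.

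The map $g\mapsto gv_\lambda$ is a global section $s_\lambda$ of $\sigma\otimes\cO(\lambda)$ on $Y$. The lift $x\mapsto g(x)$ of $X\to Y$ to $\widetilde Y$ trivializes $\cO(\lambda)$ over $X$. So $\omega=s_\lambda\otimes\omega'$, where $\omega'$ is a nowhere vanishing $G_0$-invariant $T$-eigensection over $X$ of $\Omega^{n-1}\otimes\cO(-\lambda)$. Its $N$-th power descends to $Y-D$, and its divisor on $Y$ has the form $N\sum_i\beta_iD_i$. By formula (\ref{deg}) and Lemma \ref{kempf} (a),
$$(q+1)\beta_j-q\beta_{j+1}-\beta_{j-1}=q-1-(\lambda_j-\lambda_{j+1})\ge0.$$
Thus if the minimum of $\beta_0,\ldots,\beta_n$ is attained at some $0<j<n$, it is also attained at $j-1$. So it equals $\beta_0=0$, and $\omega$ has non-negative order along $D$.\hfill$\Box$\\

Let $P_r$ be the space of functions on $X$ which are restrictions of polynomials of degree $\le rN$. It is stable under $G_0\times T$, and $\partial_iP_r\subset P_{r+1}$ by formula (\ref{ode}). Hence the spaces $C_r^b=\bigoplus_{|I|=b}P_{r+b}\,dc_I$ form a $G_0$-stable complex $C_r^\bullet$ of forms on $X$.

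\begin{lem}\label{bounds} (a) $\cK_\theta^\bullet\subset C_2^\bullet$.

(b) If $n(q-1)\ge\mu_1\ge\ldots\ge\mu_n\ge0$, then the matrix coefficients of $g(x)$ and of $g(x)^{-1}$ on $L(\mu)$ belong to $P_n$.

(c) The map $H^a(G_0,\sigma\otimes P_r)\to H^a(G_0,\sigma\otimes P_{r+2n})$ is zero for $a>0$.

(d) Each element of $P_r^{G_0}$ is a polynomial of degree $\le2r$ in $c_1,\ldots,c_{n-1}$.
\end{lem}

{\sc Proof:} (a) Work at the generic point of a rational hyperplane, i.e.\ of a component of $D_{n-1}$. A linear form $\ell$ which does not vanish there has order $-(q-1)/N$ as a function on $X$. By formula (\ref{ode}), the vector field $\ell^{1-q^i}\partial_i$ descends to ${\mathbb P}^{n-1}$, where it is regular at our point and tangent to the hyperplane. So contraction with $\partial_i$ lowers the order of a logarithmic form by less than $1$. The coefficient of $D_{n-1}$ in $R$ is $2n-2$. Hence the coefficient $s$ of $dc_I$ in an element of $\cK^b_\theta$ is a $T$-eigenfunction of order $>-3n$. Write $s$ as the restriction of a homogeneous rational function $P$ of degree $d$ with $N<d\le2N$. Then $P$ is regular outside the rational hyperplanes, and along each of them it has order $>-3n+(q-1)d/N>0$. So $P$ is a polynomial and $s\in P_2$.

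(b) Both $L(\mu)$ and $L(\mu)^*\otimes\det^{n(q-1)}$ are polynomial representations whose weights have all entries between $0$ and $n(q-1)$. Their matrix coefficients have degree $\le n(q-1)$ in each column of $g$, hence degree $\le n(q-1)(1+q+\ldots+q^{n-1})=nN$ in $x$. Finally, $\det g(x)^{q-1}=\pm1$ on $X$.

(c) The Steinberg module ${\rm St}=L((q-1)(n-1,\ldots,1,0))$ is projective over $G_0$. So there is an $\F$-linear endomorphism $\Xi$ of ${\rm St}$ with $\sum_{\gamma\in G_0}\gamma^{-1}\Xi\gamma=1$. Let $\tau(x)$ be a diagonal matrix coefficient of $g(x)^{-1}\Xi g(x)$. Then $\sum_\gamma\gamma\tau=1$, and $\tau\in P_{2n}$ by (b). The inclusion $P_r\to P_{r+2n}$ is the composite of the equivariant maps
$$P_r\to\F[G_0]\otimes P_r,\quad s\mapsto\sum_\gamma\gamma\otimes s,\qquad\quad\F[G_0]\otimes P_r\to P_{r+2n},\quad\gamma\otimes s\mapsto(\gamma\tau)s,$$
and $\sigma\otimes\F[G_0]\otimes P_r$ is a free $\F[G_0]$-module.

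(d) We may assume that the element is a $T$-eigenfunction. It is then the restriction of a homogeneous polynomial of degree $\le rN$. A homogeneous polynomial of given degree is determined by its restriction to $X$, so this one is $G_0$-invariant, hence a polynomial in $c_0,\ldots,c_{n-1}$. Each $c_i$ has degree $\ge N/2$.\hfill$\Box$\\

Put $h=4n(n-1)$. The matrices $J_i$ act on $\sigma$ as elements of the Lie algebra of $\GL_n$.

\begin{lem}\label{verma} There is a linear form $\xi$ on $\sigma$ with $\xi(J_1^h\cdots J_{n-1}^hv_\lambda)=1$ and $\xi\circ J_i^{h+1}=0$ for all $i$.
\end{lem}

{\sc Proof:} By Steinberg's theorem, $\sigma$ is the tensor product of $L(\lambda^{(0)})$ and a Frobenius twist, and the Lie algebra acts trivially on the latter. So it is enough to treat $L(\mu)$ for $\mu=\lambda^{(0)}$. Put $\beta=h\sum_{a=2}^n(\varepsilon_1-\varepsilon_a)$. The coefficients of the simple roots in $\beta$ are at most $h(n-1)$, and $h(n-1)+n\le4n^3$.

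Suppose that $L(\mu-\nu)$ with $0\le\nu\le\beta$ is a composition factor of the Weyl module of highest weight $\mu$. Then $|\nu_a|\le h(n-1)$ for all $a$. By the linkage principle, the numbers $\mu_a-\nu_a-a$ are, modulo $p$, a permutation of the numbers $\mu_a-a$. Genericity forces this permutation to be trivial, and then $\nu=0$. So $L(\mu)$ and the Weyl module have the same $(\mu-\beta)$-weight space.

As $\mu_a-\mu_{a+1}\ge h(n-1)$ for all $a<n$, the dimension of this weight space is the value at $\beta$ of Kostant's partition function. Hence it has a basis consisting of all the vectors $J_1^{(m_1)}\cdots J_{n-1}^{(m_{n-1})}Mv_\mu$ of weight $\mu-\beta$. Here $J_i^{(m)}$ is a divided power, and $M$ is an ordered monomial in divided powers of the other negative root vectors. Let $\xi$ be the coordinate function of $J_1^{(h)}\cdots J_{n-1}^{(h)}v_\mu$, extended by zero to the other weight spaces. The image of $J_i^{h+1}$ is spanned by vectors of the above shape with $m_i>h$, so $\xi$ kills it. As $h<p$, we have $\xi(J_1^h\cdots J_{n-1}^hv_\mu)=(h!)^{n-1}\ne0$, and we rescale $\xi$.\hfill$\Box$\\

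\begin{satz}\label{socle} The class of $\omega$ is a non-zero element of $(\sigma\otimes H_\theta)^{G_0}$. In particular, Theorem C holds.
\end{satz}

{\sc Proof:} Suppose that the class is zero. By Proposition \ref{vanish} we have
$${\mathbb H}^{n-1}(G_0,\sigma\otimes\cK_\theta^\bullet)=(\sigma\otimes H_\theta)^{G_0}.$$
So $\omega$ is a coboundary in the total complex of $G_0$-cochains with values in $\sigma\otimes\cK^\bullet_\theta$. By Lemma \ref{bounds} (a) it is the total coboundary of some $\eta=\eta_0+\ldots+\eta_{n-2}$, where $\eta_a$ is an $a$-cochain with values in $\sigma\otimes C_r^{n-2-a}$ and $r=2$.

Let $a$ be maximal with $\eta_a\ne0$. Then $\eta_a$ is a group cocycle. If $a>0$, it becomes a group coboundary once $r$ is replaced by $r+2n$, by Lemma \ref{bounds} (c). Subtracting a total coboundary from $\eta$ we can then lower $a$. After at most $n-2$ steps we arrive at a $G_0$-invariant $\sigma$-valued form $\eta$ with $d\eta=\omega$, whose coefficients lie in $\sigma\otimes P_{r}$ for
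$$r=2+2n(n-2)+(n-2)=2n^2-3n.$$

Write the coefficient of $\bigwedge_{j\ne i}dc_j$ in $\eta$ as $(-1)^{i-1}g(x)w_i$. The function $w_i:X\to\sigma$ is constant on $G_0$-orbits, and by Lemma \ref{bounds} (b) it lies in $\sigma\otimes P_{2n^2-2n}$. By Lemma \ref{bounds} (d) it is a polynomial of degree $\le h$ in $c_1,\ldots,c_{n-1}$ with coefficients in $\sigma$. In view of formula (\ref{ode}), the equation $d\eta=\omega$ reads
\begin{equation}\label{const}v_\lambda=\sum_{i=1}^{n-1}\Big(\frac{\partial}{\partial c_i}-J_i\Big)w_i.\end{equation}

We show that this is impossible. On $\sigma$-valued polynomials of degree $\le h$ in each variable, define a linear form $\Phi$ by
$$\Phi\Big(w\prod_ic_i^{m_i}\Big)=\Big(\prod_im_i!\Big)\,\xi\Big(\prod_iJ_i^{h-m_i}w\Big)\qquad\mbox{ for }w\in\sigma,$$
with $\xi$ as in Lemma \ref{verma}. Apply $\Phi$ to $(\partial/\partial c_i-J_i)(w\prod_jc_j^{m_j})$. If $m_i>0$, the two terms cancel. If $m_i=0$, the first term is zero, and the second one vanishes because $\xi\circ J_i^{h+1}=0$. So $\Phi$ kills the right hand side of formula (\ref{const}). But $\Phi(v_\lambda)=1$.\hfill$\Box$

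\section{The functor}

\subsection{The first Drinfeld covering}

Let $\fX$ be Drinfeld's formal scheme over $\cO_{\breve F}$. It classifies special formal modules over the maximal order in the division algebra of invariant $1/n$ over $F$, together with a quasi-isogeny of arbitrary height to a fixed one (\cite{rz} chapter 3). It is a disjoint union, indexed by $\Z$, of copies of the strictly semistable model of Drinfeld's symmetric space of dimension $n-1$. Let $\Sigma$ be the first covering of its generic fibre. This is a torsor under the multiplicative group of the residue field of the division algebra. The group $G$ acts on $\fX$ and $\Sigma$, and both carry Weil descent data. All these structures commute with each other.

Put $F'=\breve F(\varpi')$ with $(\varpi')^N=\varpi$. Let $\fY$ be the normalization of $\fX\times\cO_{F'}$ in $\Sigma\times F'$, and let $Z$ be its special fibre.

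The irreducible components $Y_v$ of the special fibre of $\fX$ are indexed by the pairs $v$ consisting of a vertex of the building and an integer. They form $n$ orbits under $G$. Each orbit contains some $v$ with stabilizer $K$, and the $n$ components through a most singular point represent all the orbits. For a suitable identification $K/K_1\cong G_0$ we have the following. For $v$ with stabilizer $K$, the component $Y_v$ is $K$-equivariantly isomorphic to $Y$, and $D$ is its intersection with the other components. By a theorem of Wang (\cite{wang} section 2.5), the restriction of $Z$ to $Y-D$ is the torsor $X$, with $K$ acting through $G_0$. We use one such $v$ to identify the Galois group of $\Sigma$ with $T$. The others are its translates under powers of a uniformizer of the division algebra, so for them the identification differs by a power of $t\mapsto t^q$. This does not affect the set $\Theta$.

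Give $\fX$ and $\fY$ the log structures defined by their special fibres. As $N$ is prime to $p$, the map $\fY\to\fX\times\cO_{F'}$ is Kummer log \'etale: \'etale locally it is obtained by extracting an $N$-th root of a monomial in the equations of the $Y_v$ and normalizing. So $\fY$ is log smooth over $\cO_{F'}$. Let $\Omega_Z^\bullet$ be the logarithmic de Rham complex of $Z$ over the standard log point. It is graded by the characters $(\theta,b)\in(\Z/N)^2$ of $T\times\Gal(F'/\breve F)$, where $\varpi'$ has degree $(0,1)$.

Let ${\rm val}_v$ be the valuation along $Y_v$, with ${\rm val}_v(\varpi)=1$. For a local $\theta$-eigenfunction $s$ on $\Sigma$ put ${\rm val}_v(s)={\rm val}_v(s^N)/N$. Its class $a_v(\theta)\in\frac1N\Z/\Z$ is independent of $s$ and additive in $\theta$, and it depends only on the $G$-orbit of $v$. Put $H=\bigoplus_{\theta\in\Theta}H_\theta$.

\begin{lem}\label{fibre} (a) The reduction of $\fY$ modulo $p$ is of Cartier type.

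(b) If $\theta\in\Theta$ and if $v$, $w$ lie in different $G$-orbits, then $\Vert a_v(\theta)-a_w(\theta)\Vert>2en^2/p$.

(c) The $\Theta$-part of ${\mathbb H}^j(Z,\Omega_Z^\bullet)$ is zero for $j\ne n-1$. For $j=n-1$ it is a direct sum of $n$ copies of the $G$-module $\Hom_{\F[K]}(\F[G],H)$ coinduced from $H$. Its $(\theta,b)$-component is zero unless $a_v(\theta)=-b/N$ for some $v$.
\end{lem}

{\sc Proof:} Let ${\mathcal I}_{\theta,b}$ be the sheaf on $\fX$ of $\theta$-eigenfunctions $s$ on $\Sigma$ with ${\rm val}_v(s)\ge-b/N$ for all $v$. It is invertible, since $\fX$ is regular. An element $(\varpi')^bs$ is integral if and only if its $N$-th power is. Hence
$$\cO_\fY=\bigoplus_\theta\bigoplus_{b=0}^{N-1}(\varpi')^b{\mathcal I}_{\theta,b},\qquad\qquad\cO_Z=\bigoplus_\theta\bigoplus_{b=0}^{N-1}{\mathcal I}_{\theta,b}/{\mathcal I}_{\theta,b-1}.$$
The $(\theta,b)$-summand of $\cO_Z$ is a line bundle on the union of those $Y_v$ with $a_v(\theta)=-b/N$. A non-zero homogeneous section of $\cO_Z$ has valuation zero along some $Y_v$, so it is not nilpotent. Thus $Z$ is reduced. A log smooth integral morphism with reduced fibres is saturated, and saturated morphisms in characteristic $p$ are of Cartier type (\cite{tsuji} chapter II). This gives (a).

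Let $v$ have stabilizer $K$, and use $Y_v$ to identify the Galois group of $\Sigma$ with $T$. Choose $b$ with $a_v(\theta)=-b/N$, and let $s$ be a local generator of $(\varpi')^b{\mathcal I}_{\theta,b}$. Its valuation along $Y_w$ is the representative in $[0,1)$ of $a_w(\theta)-a_v(\theta)$. Looking at $s^N$, we see that this is also the order along $Y_v\cap Y_w$ of the eigenfunction which $s$ induces on $X$. Hence $s$ induces a generator of $\cL_\theta$ on $Y_v$, and
$$a_w(\theta)-a_v(\theta)\equiv\alpha_i(\theta)\qquad\mbox{ if }Y_v\cap Y_w\mbox{ is a component of }D_i.$$
Now $v$ and its neighbours represent all $G$-orbits. So each difference in (b) has the form $\pm q^j(q^i-1)\theta/N$ with $1\le i\le n-1$, and (b) follows.

For $\theta\in\Theta$, statement (b) shows that the $Y_v$ with $a_v(\theta)=-b/N$ are pairwise disjoint. So the $\theta$-part of $\cO_Z$ is the direct sum, over all $v$, of line bundles on the $Y_v$, which we have just identified. By log \'etaleness, $\Omega_Z^1$ is the pullback of the sheaf of relative logarithmic differentials of $\fX$, whose restriction to $Y_v$ is $\Omega^1$. Hence the $\Theta$-part of $\Omega_Z^\bullet$ is the locally finite direct sum of complexes on the $Y_v$, each isomorphic to $\bigoplus_{\theta\in\Theta}\Omega^\bullet\otimes\cL_\theta$. (The differentials agree because they do over $Y-D$.) Now apply Proposition \ref{vanish}.\hfill$\Box$

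\subsection{Breuil--Kisin cohomology}

Put $\fS=W(\F)[[u]]$, with Frobenius $\varphi(u)=u^p$ and with the log structure generated by $u$. The minimal polynomial $E\in\fS$ of $\varpi'$ satisfies $E\equiv u^{eN}$ modulo $p$. Choose compatible $p$-power roots of $\varpi'$ in $\overline F$. They define an embedding of $\F[[u]]$ into the tilt $C^\flat$. Let $F_\infty$ be the extension of $F$ generated by their $N$-th powers, and let $W_\infty$ be the intersection of $\Gal(\overline F/F_\infty)$ with the Weil group $W_F$. The action of $W_\infty$ on $W(C^\flat)$ preserves $\fS$, multiplying $u$ by $N$-th roots of unity. Through the Weil descent datum, $W_\infty$ acts compatibly on $\fY$. The inertia subgroup of $W_\infty$ acts on $\fS$ and $\fY$ through its quotient $\Gal(F'/\breve F)$.

Let $\Delta$ be the log prismatic cohomology of $\fY$ over $(\fS,(E))$, as defined by Koshikawa \cite{kos}. It is a derived $(p,E)$-complete complex of \'etale sheaves of $\fS$-modules on $\fY$, with a Frobenius $\varphi^*\Delta\to\Delta$. Write $\Delta_1=\Delta\otimes^L\F_p$. By Lemma \ref{fibre} (a), the functorial comparison isomorphisms of \cite{ky} Theorem 2 apply. We use them in the following form.

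\begin{itemize}
\item[(P1)] The Frobenius twist of $\Delta\otimes^L_\fS\F$ is isomorphic to $\Omega_Z^\bullet$. This is the de Rham comparison, reduced modulo $\varpi'$.
\item[(P2)] There is a map $\psi:\Delta\to\varphi^*\Delta$ such that the composite $\varphi^*\Delta\to\Delta\to\varphi^*\Delta$ is multiplication by $E^{n-1}$. Indeed, the Frobenius identifies $\varphi^*\Delta$ with $L\eta_E\Delta$, and $\Delta$ lies in degrees $0,\ldots,n-1$; compare \cite{bs} section 15.
\item[(P3)] Let $\fY'$ be proper and log smooth over $\cO_{F'}$, of Cartier type modulo $p$, with trivial log structure on its generic fibre $\Sigma'$. Then
$$H^j_{\rm et}(\Sigma'_C,\F_p)\cong\big(H^j(\fY',\Delta_1)\otimes_{\F[[u]]}C^\flat\big)^{\varphi=1}.$$
This combines base change with the \'etale comparison, and uses that $\varphi-1$ is surjective on finite dimensional \'etale $\varphi$-modules over $C^\flat$.
\end{itemize}

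{\bf Definition:} $\fM$ is the $\Theta$-part of $H^{n-1}(\fY,\Delta_1)$.\\

This is an $\F[[u]]$-module with a linear action of $G$. As $p\Theta=\Theta$, it carries semilinear actions of $\varphi$ and $W_\infty$, and the three actions commute. We do not put a topology on $G$ here. Put $\kappa=e(n-1)N$.

\begin{pro}\label{bk} (a) The $\Theta$-part of $H^j(\fY,\Delta_1)$ is zero for $j\ne n-1$. The module $\fM$ is $u$-torsion free and $u$-adically complete. Up to a Frobenius twist, $\fM/u\fM$ is the $G$-module described in Lemma \ref{fibre} (c).

(b) The linearized Frobenius $\varphi^*\fM\to\fM$ is injective. If $y\in\fM$ is not in $u\fM$, then $\varphi(y)$ is not in $u^{\kappa+1}\fM$.

(c) There is an integer $r>\kappa/(p-1)$ such that $\fM/u^r\fM\to\fM/u\fM$ has a $G$-equivariant $\F$-linear section.
\end{pro}

{\sc Proof:} (a) Let $\fM^j$ be the $\Theta$-part of $H^j(\fY,\Delta_1)$. It is derived $u$-complete. By (P1), the $\Theta$-part of ${\mathbb H}^j(Z,\Omega_Z^\bullet)$ is, up to a Frobenius twist, an extension of $\fM^{j+1}[u]$ by $\fM^j/u\fM^j$. Lemma \ref{fibre} (c) gives $\fM^j/u\fM^j=0$, hence $\fM^j=0$, for $j\ne n-1$. It also gives $\fM[u]=0$ and the description of $\fM/u\fM$. A derived complete torsion free module is complete.

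(b) By (P2) there is a linear map $\fM\to\varphi^*\fM$ whose composite with $\varphi^*\fM\to\fM$ is multiplication by $u^\kappa$ on the torsion free module $\varphi^*\fM$. This proves injectivity. If $\varphi(y)\in u^{\kappa+1}\fM$, it also shows $1\otimes y\in u\varphi^*\fM$, hence $y\in u\fM$.

(c) The module $\fM$ is graded by the pairs $(\theta,b)$. The grading is preserved by $G$, and $u$ has degree $(0,1)$. Suppose that $\fM/u\fM$ is non-zero in degree $(\theta,b)$. Then its Frobenius twist is non-zero in degree $(p\theta,pb)$, so $a_v(\theta)=-b/N$ for some $v$. Let $r$ be the smallest integer larger than $2en^2N/p$; then $\kappa/(p-1)<r\le N$. By Lemma \ref{fibre} (b), $\fM/u\fM$ is zero in degree $(\theta,b-j)$ for $0<j<r$. Hence $\fM/u^r\fM\to\fM/u\fM$ is bijective in degree $(\theta,b)$. The inverses of these bijections form the section.\hfill$\Box$

\subsection{Galois representations from admissible representations}

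Let $\pi$ be an admissible representation of $G$ over $k$. Put $\pi^\vee=\Hom_{\F_p}(\pi,\F_p)$ and
$$\fM(\pi)=\Hom_{\F_p[G]}(\pi^\vee,\fM),\qquad\qquad\fM_r(\pi)=\Hom_{\F_p[G]}(\pi^\vee,\fM/u^r\fM).$$
No continuity is imposed on the homomorphisms. The field $k$ acts through $\pi$, while $\F[[u]]$ and $W_\infty$ act through $\fM$, as does $\varphi$ on $\fM(\pi)$.

\begin{lem}\label{finite} Up to a Frobenius twist, $\fM_1(\pi)$ is a direct sum of $n$ copies of $(\pi\otimes_{\F_p}H)^K$. Each $\fM_r(\pi)$ is finite dimensional over $\F$. The module $\fM(\pi)$ is finite free over $\F[[u]]$, and $\fM(\pi)[1/u]$ is an \'etale $\varphi$-module.
\end{lem}

{\sc Proof:} By Proposition \ref{bk} (a) and Frobenius reciprocity, $\fM_1(\pi)$ is a sum of $n$ copies of $\Hom_{\F_p[K]}(\pi^\vee,H)$. Let $\gamma_1,\ldots,\gamma_s$ be topological generators of $K_1$. Then $\pi^{K_1}$ is the kernel of $(\gamma_i^{-1}-1)_i:\pi\to\pi^s$. Dually, $(\pi^{K_1})^\vee=\pi^\vee/\sum_i(\gamma_i-1)\pi^\vee$. So every $K$-equivariant map $\pi^\vee\to H$ factors through the finite group $(\pi^{K_1})^\vee$. This proves the first statement, and the second one follows by d\'evissage.

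The module $\fM(\pi)=\varprojlim\fM_r(\pi)$ is complete and torsion free, and its reduction modulo $u$ embeds into $\fM_1(\pi)$. So it is finite free. The Frobenius of $\F[[u]]$ is finite free, hence $\varphi^*\fM(\pi)=\Hom_{\F_p[G]}(\pi^\vee,\varphi^*\fM)$. By Proposition \ref{bk} (b) this maps injectively to $\fM(\pi)$, which has the same rank.\hfill$\Box$\\

{\bf Definition:} $V(\pi)=(\fM(\pi)\otimes_{\F[[u]]}C^\flat)^{\varphi=1}$.\\

This is a continuous representation of $W_\infty$ on a finite dimensional $k$-vector space, so it extends to $\Gal(\overline F/F_\infty)$. Its dimension over $\F_p$ is the rank of $\fM(\pi)$. The functor $V$ is covariant and left exact.

Semisimple mod $p$ representations of $\Gal(\overline F/F)$ and of $\Gal(\overline F/F_\infty)$ are trivial on wild inertia. As $F_\infty/F$ is totally wildly ramified, the two groups have the same tame quotient. So restriction is an equivalence between their categories of semisimple representations. We let $\rho(\pi)$ be the representation of $\Gal(\overline F/F)$ which corresponds to the semisimplification of $V(\pi)$.

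\begin{pro}\label{nonzero} If $\fM_1(\pi)\ne0$ then $V(\pi)\ne0$. This is the case if $\pi$ has a generic weight.
\end{pro}

{\sc Proof:} The second statement follows from Theorem \ref{socle} and Lemma \ref{finite}. For the first one, call $x\in\fM_r(\pi)$ primitive if its image in $\fM_1(\pi)$ is non-zero. By Proposition \ref{bk} (c) there is a primitive $x\in\fM_r(\pi)$ for some $r>\kappa/(p-1)$.

The Frobenius induces an additive $G$-equivariant map $\fM/u^r\fM\to\fM/u^{pr}\fM$, so we may form $\varphi\circ x\in\fM_{pr}(\pi)$. Let $s\le pr$ be maximal such that it takes values in $u^s\fM/u^{pr}\fM$. As $pr>\kappa$, Proposition \ref{bk} (b) shows $s\le\kappa$. Dividing by $u^s$ we obtain a primitive element of $\fM_{pr-s}(\pi)$, and $pr-s\ge pr-\kappa>r$.

Repeating this, we see that the image of $\fM_r(\pi)$ in $\fM_1(\pi)$ is non-zero for every $r$. The $\fM_r(\pi)$ are finite dimensional. Hence the intersection of these images is non-zero, and $\fM(\pi)=\varprojlim\fM_r(\pi)$ maps onto it.\hfill$\Box$

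\section{Subrepresentations of Hecke eigenspaces}

\subsection{Compact quotients}

Let $\cS$ be a finite disjoint union of $G$-spaces $\Gamma\backslash G$, where each $\Gamma\subset G$ is discrete and cocompact. Assume that each $\Gamma$ is so small that $Y_v\cap\gamma Y_v=\emptyset$ for all $v$ and all $\gamma\ne1$ in $\Gamma$. Then $\fY_\cS=\coprod\Gamma\backslash\fY$ is a proper formal scheme which is locally isomorphic to $\fY$. Its generic fibre is the base change to $F'$ of $\Sigma_\cS=\coprod\Gamma\backslash\Sigma$. Let $C^\infty(\cS,k)$ be the admissible representation of $G$ on the locally constant functions $\cS\to k$.

As $p\Theta=\Theta$, the projector onto $\Theta$-parts lies in $\Z_p[T]$. We indicate its image by a subscript $\Theta$.

\begin{pro}\label{quot} We have $H^j_{\rm et}(\Sigma_{\cS,C},k)_\Theta=0$ for $j<n-1$. There is a $W_\infty$-equivariant injection
$$V(C^\infty(\cS,k))\longrightarrow H^{n-1}_{\rm et}(\Sigma_{\cS,C},k)_\Theta,$$
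functorial in $\cS$. For a surjection $\cS'\to\cS$, pullback is injective on both sides.
\end{pro}

{\sc Proof:} We argue with coefficients $\F_p$ and tensor with $k$ at the end. Consider the descent spectral sequences of the coverings $\fY\to\Gamma\backslash\fY$. By Proposition \ref{bk} (a) they show that $H^j(\fY_\cS,\Delta_1)_\Theta=0$ for $j<n-1$, and that $H^{n-1}(\fY_\cS,\Delta_1)_\Theta=\bigoplus\fM^\Gamma$. The latter is the module of $G$-equivariant maps from the set $\cS$ to $\fM$.

Each point of $\cS$ defines an element of $C^\infty(\cS,\F_p)^\vee$. Evaluation at these elements is a map
$$\fM(C^\infty(\cS,\F_p))\longrightarrow H^{n-1}(\fY_\cS,\Delta_1)_\Theta,$$
which commutes with $\varphi$ and $W_\infty$ and is functorial in $\cS$. To see that it is injective, take a non-zero $x$ in the source. After dividing by a power of $u$, we may assume that $x$ is non-zero modulo $u$. By the proof of Lemma \ref{finite}, its reduction is given by maps $(C^\infty(\cS,\F_p)^{K_1})^\vee\to H$ which are not all zero. Their source is spanned by the points of $\cS$. So $x$ does not vanish on all points.

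Now apply (P3). The last statement is clear from the description by maps from $\cS$ to $\fM$.\hfill$\Box$

\subsection{Unitary groups}\label{global}

Let $\widetilde F$ be a CM field containing an imaginary quadratic field in which $p$ splits, and let $w$ be a place of $\widetilde F$ with completion $F$. Take a central division algebra of degree $n$ over $\widetilde F$ with invariant $1/n$ at $w$ and with an involution of the second kind. Let ${\mathcal G}$ be the associated unitary similitude group over $\Q$, of signature $(1,n-1)$ at one real place and definite at the others, as in the setting of \cite{rz} Theorem 6.50. Let ${\mathcal J}$ be the inner form of ${\mathcal G}$ which appears in that theorem. It is compact modulo centre at infinity and agrees with ${\mathcal G}$ at the finite places other than $p$, and
$${\mathcal J}(\Q_p)=G\times\Q_p^\times\times(\mbox{factors at the other places above }p).$$

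Let $U$ be a sufficiently small compact open subgroup of the product of all factors of ${\mathcal J}({\mathbb A}_f)$ other than $G$, with component $\Z_p^\times$ in $\Q_p^\times$. Put
$$\cS={\mathcal J}(\Q)\backslash{\mathcal J}({\mathbb A}_f)/U,\qquad\qquad S=C^\infty(\cS,k).$$
Then $\cS$ is a $G$-space of the kind considered above. Let ${\rm Sh}$ be the Shimura variety of ${\mathcal G}$ over $\widetilde F$ whose level is the product of $U$ and the group of principal units of the division algebra at $w$. It is smooth and projective of dimension $n-1$. We need two known facts about it; see also \cite{liu} sections 2 and 3.

\begin{itemize}
\item[(G1)] (Rapoport and Zink \cite{rz} 6.50, 6.51; Varshavsky \cite{var}.) The rigid analytic space attached to ${\rm Sh}\times\breve F$ is isomorphic to $\Sigma_\cS$. The isomorphism is compatible with $T$ and, as $U$ varies, with ${\mathcal J}({\mathbb A}_f^p)$. The natural Weil descent datum on ${\rm Sh}\times\breve F$ corresponds to the one coming from $\Sigma$, composed with the action on $\cS$ of a fixed central element $z\in{\mathcal J}(\Q_p)$ with trivial component in $G$.
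\item[(G2)] (Kottwitz \cite{kot} Theorem 1; Harris and Taylor \cite{ht} section VII.1.) To each system of spherical Hecke eigenvalues in $H^{n-1}_{\rm et}({\rm Sh}_{\overline\Q},\overline\Q_p)$ is attached an $n$-dimensional semisimple representation of $\Gal(\overline\Q/\widetilde F)$, whose characteristic polynomials of Frobenius at almost all split places are the Hecke polynomials. Each Galois constituent of the corresponding eigenspace is a constituent of this representation.
\end{itemize}

Let ${\mathbb T}$ be the commutative $W(k)$-algebra generated by $z$ and by the spherical Hecke operators at almost all primes which split in the imaginary quadratic field. Let $\fm\subset{\mathbb T}$ be a maximal ideal with residue field $k$ and with $S[\fm]\ne0$. Let $\overline r_\fm$ be the $n$-dimensional semisimple representation of $\Gal(\overline\Q/\widetilde F)$ over $k$ with the Hecke polynomials of $\fm$. (In our theorems its existence also follows from the proof below.) We let $\rb_\fm$ be the restriction of $\overline r_\fm$ to $\Gal(\overline F/F)$, twisted by the unramified character which cancels the contribution of the scalar $z$ modulo $\fm$ to the Weil descent datum in (G1). Up to the usual normalizations by duals and twists, this is the local Galois representation of $\fm$ at $w$.

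\begin{satz}\label{main} Let $\pi\subset S[\fm]$ be a subrepresentation with a generic weight. Then $\rho(\pi)$ is non-zero, and each of its irreducible constituents is a constituent of $\rb_\fm$.
\end{satz}

{\sc Proof:} We have $V(\pi)\ne0$ by Proposition \ref{nonzero}. Write $H^j(-)=H^j_{\rm et}({\rm Sh}_{\overline\Q},-)_\Theta$. Proposition \ref{quot} and (G1) give an injection $V(S)\to H^{n-1}(k)$. It commutes with $z$. As $U$ varies, these injections commute with ${\mathcal J}({\mathbb A}_f^p)$, and the transition maps are injective. After pullback to a smaller level, a Hecke operator becomes a sum of translations. Hence the injection is ${\mathbb T}$-linear. Since $V$ is left exact and $\fm$ kills $\pi$, we obtain
\begin{equation}\label{emb}0\ne V(\pi)\subset H^{n-1}(k)[\fm].\end{equation}
By (G1) this inclusion is $W_\infty$-equivariant, once its target is twisted by the unramified character used in the definition of $\rb_\fm$.

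By Proposition \ref{quot} we have $H^j(\F_p)=0$ for $j<n-1$. As $\Theta=-\Theta$, Poincar\'e duality gives the same for $j>n-1$. Therefore $H^{n-1}(W(k))$ is torsion free, and its reduction modulo $p$ is $H^{n-1}(k)$. So $H^{n-1}(k)_\fm$ is the reduction of a lattice in characteristic zero, in which all systems of Hecke eigenvalues lift $\fm$. By (G2), the Chebotarev density theorem and the Brauer--Nesbitt theorem, all its Galois constituents are constituents of $\overline r_\fm$.

Formula (\ref{emb}) now shows that each constituent of $V(\pi)$ is a constituent of the restriction of $\rb_\fm$ to $\Gal(\overline F/F_\infty)$. By the definition of $\rho(\pi)$ this is the claim.\hfill$\Box$\\

{\sc Proof of Theorems A and B:} Theorem B is Theorem \ref{main}. The representation $\rho(\pi)$ depends only on the isomorphism class of $\pi$ and on the local choices made in section 2. So in the situation of Theorem A, any irreducible constituent of $\rho(\pi)$ is a constituent of both $\rb_\fm$ and $\rb_{\fm'}$. If $\rb_\fm$ is irreducible, it is thus a constituent of $\rb_{\fm'}$, and both have dimension $n$.\hfill$\Box$

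\end{document}
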